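\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumerate,parskip}
\usepackage[all]{xy}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\KT}{\mathbf{K}^{\mathrm{tel}}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Mapc}{\mathrm{Map}^c}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\alph{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
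\newtheorem*{introMain}{Theorem~\ref{thm:main}}
\newtheorem*{introMU}{Theorem~\ref{thm:MU}}
\newtheorem*{introPurity}{Theorem~\ref{thm:purity}}
\newtheorem*{introFinite}{Theorem~\ref{thm:finite}}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title{$K$-theory, descent, and purity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $K(n+1)$-localized algebraic $K$-theory of the $K(n)$-local sphere is obtained from that of Morava $E$-theory by taking continuous homotopy fixed points for the Morava stabilizer group, at every prime and every height $n\geq 1$. This is the $K(n+1)$-local form of a descent conjecture of Ausoni and Rognes whose telescopic form is false. The main step is a descent theorem along complex cobordism, which also shows that $L_{K(n+1)}K(R)$ depends only on the $K(n)\oplus K(n+1)$-localization of the ring spectrum $R$. For finite Galois extensions we prove the conjecture in its telescopic form, with no restriction on the group. As an application, we descend Gross--Hopkins duals along these extensions.
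\end{abstract}
\maketitle

\section{Introduction}

This note is about Galois descent for the algebraic $K$-theory of ring spectra. When Heard and Stojanoska~\cite{HS} compute the Anderson dual of $KO$ and the Gross--Hopkins dual of the $K(1)$-local sphere, they reduce both problems to $KU$. They descend first along the finite extension $KO\to KU$ and then along the profinite extension $L_{K(1)}S\to KO^\wedge_2$. At height $n$ the corresponding tool is the equivalence $L_{K(n)}S\simeq E_n^{h\G_n}$ of Devinatz and Hopkins~\cite{DH}. Ausoni and Rognes predicted that algebraic $K$-theory carries such equivalences up one chromatic level \cite{AR02}, \cite{AR08}, \cite[\S8]{RogRed}. Their prediction is the analogue for ring spectra of Thomason's descent theorem, and it is part of the same program as the arithmetic duality proposed in~\cite{RogICM}.

The conjecture has a finite form and a profinite form. The finite form asserts that $T(n+1)$-localized $K$-theory satisfies descent along every $K(n)$-local Galois extension with finite group. Clausen, Mathew, Naumann and Noel proved this when the transfer on $K_0\otimes\Q$ is surjective~\cite{CMNN20}, and when the group is a $p$-group~\cite{CMNN24}. The profinite form concerns $L_{K(n)}S\to E_n$. Burklund, Hahn, Levy and Schlank~\cite{BHLS} showed that it fails $T(n+1)$-locally, already for $n=1$. They also showed that descent along general profinite Galois extensions fails even $K(n+1)$-locally. On the other hand, Ben-Moshe, Carmeli, Schlank and Yanovski~\cite{BCSY} proved $K(n+1)$-local descent along the cyclotomic subextension of $E_n$. This is all of $E_n$ when $n=1$, but in general it accounts for only one of the $n^2$ dimensions of $\G_n$.

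Our main result treats the whole group.

\begin{introMain}
For every prime $p$, every $n\geq1$ and every closed subgroup $H\subseteq\G_n$, the map
\[ L_{K(n+1)}K(E_n^{hH})\longrightarrow \big(L_{K(n+1)}K(E_n)\big)^{hH} \]
to the continuous homotopy fixed points is an equivalence. In particular,
\[ L_{K(n+1)}K(L_{K(n)}S)\simeq \big(L_{K(n+1)}K(E_n)\big)^{h\G_n}. \]
The associated spectral sequences have a horizontal vanishing line at a finite page.
\end{introMain}

We deduce this from a statement about arbitrary ring spectra.

\begin{introMU}
For every ring spectrum $R$ and every $n\geq 1$ there is an equivalence
\[ L_{K(n+1)}K(R)\simeq \Tot L_{K(n+1)}K(R\otimes MU^{\otimes\bullet+1}). \]
The same holds with $E_{n+1}$ in place of $MU$.
\end{introMU}

The proof is short. For a connective commutative ring spectrum $M$, the map $M\to M\otimes\THH(M)$ has a circle-equivariant retraction. The retraction need not respect the cyclotomic Frobenius, but $\TC$ is an extension of only two functors, and neither of them sees the Frobenius. This gives descent for $M\otimes\TC$, and the Hopkins--Ravenel theorem removes the factor $M$. To obtain Theorem~\ref{thm:main} we then use that $L_{K(n)}S\to E_n$ becomes a completed union of \'etale extensions after base change to $E_{n+1}$.

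Theorem~\ref{thm:MU} also allows the telescopes in the purity theorem of Land, Mathew, Meier and Tamme to be replaced by Morava $K$-theories, which answers a question from~\cite{LMMT}.

\begin{introPurity}
For every ring spectrum $R$ and every $n\geq1$, the map $K(R)\to K(L_{K(n)\oplus K(n+1)}R)$ is a $K(n+1)$-equivalence.
\end{introPurity}

A separate argument, which takes the case of $p$-groups as input, settles the finite form of the conjecture.

\begin{introFinite}
Let $n\geq 1$, let $G$ be any finite group, and let $A\to B$ be a $T(n)$-local or $K(n)$-local $G$-Galois extension. Then
\[ L_{T(n+1)}K(A)\simeq\big(L_{T(n+1)}K(B)\big)^{hG}. \]
\end{introFinite}

Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:nilpotent} sets up a uniform notion of descent, and Section~\ref{sec:fiber} shows how to verify it using the circle action alone. We apply this to complex cobordism in Section~\ref{sec:MU} and to \'etale extensions in Section~\ref{sec:etale}, and we combine the two in Section~\ref{sec:sphere} to prove Theorem~\ref{thm:main}. Section~\ref{sec:finite}, on finite groups, depends only on Section~\ref{sec:background}. In Section~\ref{sec:duality} we return to duality.

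\begin{rem}
Descent along $S\to MU$ was proposed by Rognes~\cite[\S9]{RogRed}. Dundas and Rognes~\cite{DR} proved it for the unlocalized $K$-theory of connective ring spectra by a connectivity estimate. That does not imply Theorem~\ref{thm:MU}, because localization does not commute with totalization. Our notion of nilpotence is descendability~\cite{Mat16}, transposed to functors. \'Etale hyperdescent for localized $K$-theory is due to Clausen and Mathew~\cite{CM}; Section~\ref{sec:etale} gives a direct proof of the uniform version that we need. In Section~\ref{sec:finite}, the reduction to cyclic groups follows~\cite{LRRV}, and Lemma~\ref{lem:sector} is modeled on Segal's localization theorem in equivariant $K$-theory.
\end{rem}

\section*{Conventions}
We fix a prime $p$ and an integer $n\geq1$. A \emph{ring} is an $\mathbb{E}_1$-ring spectrum, a \emph{commutative ring} is an $\mathbb{E}_\infty$-ring spectrum, $S$ is the sphere, and $\otimes$ is the smash product. The circle group is $\T$, and all group actions are Borel actions. The functors $\TC$, $\TC^-$ and $\TP$ are $p$-completed. As usual $T(i)$ is the telescope of a $v_i$-self map of a finite spectrum of type $i$. We abbreviate
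\[ \KK=L_{K(n+1)}K,\qquad \KT=L_{T(n+1)}K. \]
Colimits and smash products of values of these functors are formed in the corresponding local category.

\section{Background on localized $K$-theory}\label{sec:background}

We call a map of spectra a \emph{local equivalence} if it is a $T(n)\oplus T(n+1)$-equivalence. Local equivalences are preserved by colimits and by relative tensor products. The connective cover $\tau_{\geq0}X\to X$ is one, since bounded above spectra are $T(i)$-acyclic for $i\geq1$. The spectra $T(i)$ and $K(i)$ have the same acyclics among $MU$-modules, and also among $E_n$-local spectra~\cite[Ch.~7--8]{Rav}. In particular, a $K(n)$-equivalence between $E_n$-local spectra is a local equivalence.

\begin{theorem}[\cite{LMMT,CMNN24}]\label{thm:LMMT}\leavevmode
\begin{enumerate}[(a)]
\item A map of rings which is a local equivalence induces an equivalence on $\KT$, and hence on $\KK$.
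\item For a connective ring $R$, the trace $K(R)\to\TC(R)$ is a $T(n+1)$-equivalence.
\end{enumerate}
\end{theorem}

Since $K$-theory commutes with filtered colimits, (a) also shows that $\KT$ vanishes on any small stable $\infty$-category whose mapping spectra are $T(n)\oplus T(n+1)$-acyclic.

For a bounded below cyclotomic spectrum $X$, Nikolaus and Scholze~\cite{NS} give a natural fiber sequence
\begin{equation}\label{eq:NS}
\Sigma^{-1}\TP(X)\to\TC(X)\to\TC^-(X),
\end{equation}
where $\TC^-(X)=(X^{h\T})^\wedge_p$ and $\TP(X)=(X^{t\T})^\wedge_p$. The outer terms do not commute with colimits, but the middle term does.

\begin{theorem}[{\cite[\S2]{CMM}}]\label{thm:CMM}
The functor $\TC/p$ preserves all colimits of connective cyclotomic spectra.
\end{theorem}

Write $M^{\mathrm{triv}}$ for a spectrum $M$ with the trivial cyclotomic structure. Connective spectra are generated under colimits by $S$. It follows that for $M$ connective and $X$ bounded below, the natural map
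\begin{equation}\label{eq:projection}
M\otimes\TC(X)\to\TC(M^{\mathrm{triv}}\otimes X)
\end{equation}
is a $p$-adic equivalence.

Lastly, we need the nilpotence theorem of Hopkins and Ravenel; see \cite[Ch.~8]{Rav} and \cite[\S4]{Mat16}.

\begin{theorem}\label{thm:HR}
Let $M$ be $MU$ or $\tau_{\geq0}E_{n+1}$, and let $\overline M$ be the fiber of the unit $S\to M$. For some $N$, the map $\overline M^{\otimes N}\to S$ is null after $K(n+1)$-localization.
\end{theorem}

\section{Nilpotent descent}\label{sec:nilpotent}

Let $Q\to B$ be a map of commutative rings, and let $\Phi$ be a functor from $\mathbb{E}_1$-$Q$-algebras to $K(n+1)$-local spectra. Define a new such functor by
\[ \partial_B\Phi(R)=\fib\big(\Phi(R)\to\Phi(R\otimes_QB)\big). \]
The operation $\partial_B$ is exact and comes with a transformation $\epsilon\colon\partial_B\to\mathrm{id}$. Its iterate $\partial_B^N\Phi(R)$ is the total fiber of the $N$-cube with vertices $\Phi(R\otimes_QB^{\otimes_QT})$, for $T\subseteq\{1,\dots,N\}$.

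\begin{definition}
The functor $\Phi$ is \emph{$B$-nilpotent} if, for some $N$, the map $\epsilon^N\colon\partial_B^N\Phi\to\Phi$ is null as a natural transformation. We call $Q\to B$ a \emph{descent map} if $\KK$ is $B$-nilpotent.
\end{definition}

The $B$-nilpotent functors form a thick subcategory. Closure under shifts and retracts is clear. Suppose that $\Phi'\to\Phi\to\Phi''$ is a fiber sequence, that $\epsilon^a$ is null on $\Phi'$, and that $\epsilon^b$ is null on $\Phi''$. Then $\partial_B^b\Phi\to\Phi$ lifts to $\Phi'$, so $\partial_B^{a+b}\Phi\to\Phi$ factors through the null map $\partial_B^a\Phi'\to\Phi'$. This subcategory is also closed under smashing with a spectrum and under $\partial_C$ for any commutative $Q$-algebra $C$, since these operations commute with $\partial_B$ and $\epsilon$. When $Q$ and $B$ are connective, the same remarks apply to functors defined on connective algebras.

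\begin{prop}\label{prop:tot}
If $Q\to B$ is a descent map, then for every $Q$-algebra $R$ we have
\[ \KK(R)\simeq\Tot\KK(R\otimes_QB^{\otimes_Q\bullet+1}). \]
After smashing with any finite spectrum, the Bousfield--Kan spectral sequence has a horizontal vanishing line at a finite page.
\end{prop}

\begin{proof}
The partial totalization $\Tot_{s-1}$ is the limit of the punctured $s$-cube described above; see~\cite{DR}. Hence the fibers of the maps from $\KK(R)$ to the partial totalizations form the tower $\{\partial_B^s\KK(R)\}_s$. Every $N$-fold composite in this tower is obtained by applying a power of $\partial_B$ to $\epsilon^N$, and so is null. Both claims follow.
\end{proof}

Because the null-homotopy is required to be natural, descent maps have good permanence properties.

\begin{lemma}\label{lem:formal}
Let $Q$ be a commutative ring, and let $B$ and $C$ be commutative $Q$-algebras.
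\begin{enumerate}
\item\label{it:base} If $Q\to B$ is a descent map, then so is $C\to C\otimes_QB$.
\item\label{it:refine} If there is a $Q$-algebra map $B\to C$ and $Q\to C$ is a descent map, then so is $Q\to B$.
\item\label{it:local} If $Q\to B$ and $B\to B\otimes_QC$ are descent maps, then so is $Q\to C$.
\item\label{it:invariance} Suppose that the vertical maps in the square of commutative rings
\[\xymatrix{Q'\ar[r]\ar[d]&B'\ar[d]\\ Q\ar[r]&B}\]
are local equivalences. Then one row is a descent map if and only if the other is.
\item\label{it:connective} If $Q$ and $B$ are connective and the restriction of $\KK$ to connective $Q$-algebras is $B$-nilpotent, then $Q\to B$ is a descent map.
\end{enumerate}
\end{lemma}

\begin{proof}
For \eqref{it:base}, restrict the null-homotopy along the forgetful functor from $C$-algebras to $Q$-algebras. For \eqref{it:refine}, note that $\partial_B\to\mathrm{id}$ factors through $\partial_C$.

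For \eqref{it:local}, the second hypothesis implies that $\Phi=\KK(-\otimes_QB)$ is $C$-nilpotent. The cofiber of $\partial_B^N\KK\to\KK$ has a finite filtration with quotients $\partial_B^i\Phi$ for $0\leq i<N$, so it is $C$-nilpotent as well. By the first hypothesis, $\KK$ is a retract of this cofiber when $N$ is large.

For \eqref{it:invariance}, let $R'\to R$ be a local equivalence from a $Q'$-algebra to a $Q$-algebra, compatible with $Q'\to Q$. By Theorem~\ref{thm:LMMT}(a), it induces an equivalence between the cubes defining $\partial_{B'}^N\KK(R')$ and $\partial_B^N\KK(R)$. Taking $R'=R$ transports a null-homotopy from the top row to the bottom row, and taking $R=Q\otimes_{Q'}R'$ transports one the other way. The same argument with $R'=\tau_{\geq0}R$ proves \eqref{it:connective}.
\end{proof}

\section{The cyclotomic fiber sequence}\label{sec:fiber}

Let $Q\to B$ be a map of connective commutative rings, and put
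\[ J_B=\fib\big(\THH(Q)\to\THH(B)\big). \]
This is a bounded below cyclotomic $\THH(Q)$-module. The functor $\THH$ is symmetric monoidal and preserves geometric realizations, so it preserves relative tensor products. For connective $Q$-algebras $R$, Theorem~\ref{thm:LMMT}(b) therefore gives a natural equivalence
\begin{equation}\label{eq:partialTC}
\partial_B^N\KK(R)\simeq L_{K(n+1)}\TC\big(J_B^{\otimes N}\otimes\THH(R)\big),
\end{equation}
where all tensor products are over $\THH(Q)$. Under this equivalence $\epsilon$ is induced by $J_B\to\THH(Q)$. The next lemma lets us ignore the Frobenius, at the cost of doubling $N$.

\begin{lemma}\label{lem:forget}
Let $Y$ be a connective commutative algebra in cyclotomic spectra, and let $f\colon J\to Y$ be a map of bounded below cyclotomic $Y$-modules. Suppose that the $p$-completion of $f$ is null as a map of $Y$-modules with $\T$-action. Then the map
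\[ \TC(J\otimes_YJ\otimes_YX)\to\TC(X) \]
induced by $f\otimes f$ is null, naturally in the bounded below cyclotomic $Y$-module $X$.
\end{lemma}

\begin{proof}
The functors $\TC^-$ and $\TP$ depend only on the underlying $p$-completed spectrum with $\T$-action. Hence $\TC^-(f\otimes X)$ and $\TP(f\otimes X)$ are null, naturally in $X$. By \eqref{eq:NS}, the transformation $\TC(f\otimes X)$ lifts to a natural transformation
\[ g_X\colon\TC(J\otimes_YX)\to\Sigma^{-1}\TP(X). \]
Naturality of $g$ with respect to the cyclotomic map $f\otimes X$ gives
\[ g_X\circ\TC(J\otimes f\otimes X)\simeq\Sigma^{-1}\TP(f\otimes X)\circ g_{J\otimes_YX}, \]
and the right side is null.
\end{proof}

\section{Descent along complex cobordism}\label{sec:MU}

\begin{theorem}\label{thm:MU}
The unit maps $S\to MU$ and $S\to E_{n+1}$ are descent maps. In particular, if $M$ is either of these rings, then $\KK(R)\simeq\Tot\KK(R\otimes M^{\otimes\bullet+1})$ for every ring $R$.
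\end{theorem}

\begin{proof}
By parts \eqref{it:invariance} and \eqref{it:connective} of Lemma~\ref{lem:formal}, we may take $M$ to be $MU$ or $\tau_{\geq0}E_{n+1}$ and consider only connective rings $R$. We proceed in two steps.
\begin{enumerate}[(a)]
\item \emph{The functor $M\otimes\KK$ is $M$-nilpotent.} Put $Y=M^{\mathrm{triv}}$. Since $M$ is commutative, collapsing the circle to a point gives a $\T$-equivariant map of commutative rings $\THH(M)\to Y$. It extends to a $Y$-linear $\T$-equivariant retraction of $Y\to Y\otimes\THH(M)$. Thus the map of cyclotomic $Y$-modules $Y\otimes J_M\to Y$ satisfies the hypothesis of Lemma~\ref{lem:forget}. Taking $X=Y\otimes\THH(R)$, we find that
\[ \TC\big(M^{\mathrm{triv}}\otimes J_M^{\otimes2}\otimes\THH(R)\big)\to\TC\big(M^{\mathrm{triv}}\otimes\THH(R)\big) \]
is null, naturally in $R$. By \eqref{eq:projection} and \eqref{eq:partialTC}, the $K(n+1)$-localization of this map is $\epsilon^2\colon M\otimes\partial_M^2\KK(R)\to M\otimes\KK(R)$.

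\item \emph{The functor $\KK$ is $M$-nilpotent.} Choose $N$ as in Theorem~\ref{thm:HR}, and let $W$ be the cofiber of $\overline M^{\otimes N}\to S$. Then $\KK$ is a retract of $W\otimes\KK$. The latter has a finite filtration with quotients $\overline M^{\otimes i}\otimes M\otimes\KK$ for $0\leq i<N$, and these are $M$-nilpotent by (a).
\end{enumerate}
The last assertion is Proposition~\ref{prop:tot}.
\end{proof}

\begin{theorem}\label{thm:purity}
If a map of rings $R\to R'$ is a $K(n)\oplus K(n+1)$-equivalence, then $\KK(R)\to\KK(R')$ is an equivalence.
\end{theorem}

\begin{proof}
For $q\geq0$, the map $R\otimes MU^{\otimes q+1}\to R'\otimes MU^{\otimes q+1}$ is a $K(n)\oplus K(n+1)$-equivalence of $MU$-modules, and hence a local equivalence. Apply Theorem~\ref{thm:LMMT}(a) in each cosimplicial degree, and then Theorem~\ref{thm:MU}.
\end{proof}

Thus the failure of the telescope conjecture is invisible to $\KK$. In particular, the two versions of Waldhausen's chromatic tower discussed in \cite[\S8]{RogRed} have the same Morava $K$-theory in heights at least two.

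\begin{cor}
The maps $K(L_{T(n)}S)\to K(L_{K(n)}S)$ and $K(L_m^fS)\to K(L_mS)$, for any $m\geq0$, are $K(n+1)$-equivalences. \qed
\end{cor}

\section{\'Etale extensions and the trace}\label{sec:etale}

A faithfully flat finite \'etale extension contains an element of trace one, which splits the extension as a map of modules. On $\THH$ this splitting need not be $\T$-equivariant. We will see that it can be made equivariant to any finite order by raising the element to a $p$-power.

Let $\T$ act on $\C^c$ by scalars, and set
\[ Z_c=S(\C^c)_+\otimes\Sigma^{-1}S/p^c. \]
These spectra with $\T$-action form a sequence over $S$. The map from the colimit $E\T_+\otimes\Sigma^{-1}S/p^\infty$ to $S$ is a $p$-adic equivalence.

\begin{lemma}\label{lem:trace}
Let $Q\to B$ be a faithfully flat finite \'etale map of connective commutative rings, and let $c\geq5$. Then $J_B\otimes Z_c\to\THH(Q)$ is null as a map of $\THH(Q)$-modules with $\T$-action.
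\end{lemma}

\begin{proof}
Write $Y=\THH(Q)$ and $Y'=\THH(B)$. By \'etale base change~\cite{Mat17}, the underlying $Y$-algebra of $Y'$ is $Y\otimes_QB$. So $Y'$ is a dualizable commutative algebra in $Y$-modules with $\T$-action, and it has an equivariant $Y$-linear trace $\tr\colon Y'\to Y$. On $\pi_0$ this is the trace of $\pi_0B$ over $\pi_0Q$. That trace is surjective and commutes with $p$th powers modulo $p$, as one checks after a base change which splits the extension. Choose $x\in\pi_0B$ with $\tr(x)=1$.

For a spectrum $X$ with $\T$-action, put
\[ \Gamma(X)=F(Z_c,X)^{h\T}=F\big(S(\C^c)_+,X\otimes S/p^c\big)^{h\T}. \]
Since $c\geq5$, the Moore spectrum $S/p^c$ admits an $\mathbb{E}_2$-ring structure~\cite{Bur}. Thus $\Gamma(Y)\to\Gamma(Y')$ is a map of $\mathbb{E}_2$-rings, and the unit of $\Gamma(Y)$ is the canonical map $Z_c\to S\to Y$. There is a spectral sequence of graded commutative rings
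\[ H^s\big(\C P^{c-1},\pi_t(Y'\otimes S/p^c)\big)\Rightarrow\pi_{t-s}\Gamma(Y'). \]
It is annihilated by a power of $p$ and vanishes for $s>2c-2$. By the Leibniz rule, $x^{p^r}$ is a permanent cycle for large $r$. Let $\tilde x\in\pi_0\Gamma(Y')$ be a lift of it.

The image of $\tr(\tilde x)$ in $\pi_0Q/p^c$ is $\tr(x^{p^r})$, which is congruent to $1$ modulo $p$ and hence is a unit. Multiplication by $\tr(\tilde x)$ is therefore an isomorphism on the spectral sequence for $\Gamma(Y)$, so $\tr(\tilde x)$ is a unit. As the trace is $\pi_0\Gamma(Y)$-linear, we may rescale $\tilde x$ so that $\tr(\tilde x)=1$.

Regard $\tilde x$ as an equivariant map $Z_c\to Y'$. The composite
\[ Y'\otimes Z_c\xrightarrow{1\otimes\tilde x}Y'\otimes Y'\to Y'\xrightarrow{\tr}Y \]
is equivariant and $Y$-linear, and it restricts to the canonical map $Y\otimes Z_c\to Y$. So the canonical map factors through $Y'\otimes Z_c$, and it is null on $J_B\otimes Z_c$.
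\end{proof}

We pass to the colimit by squaring, as in \cite[\S11]{BS}.

\begin{prop}\label{prop:etale}
Let $Q$ be a commutative ring, and let $B$ be the colimit of a sequence $B_1\to B_2\to\cdots$ of faithfully flat finite \'etale $Q$-algebras. Then $Q\to B$ is a descent map.
\end{prop}

\begin{proof}
The hypothesis passes to connective covers. By parts \eqref{it:invariance} and \eqref{it:connective} of Lemma~\ref{lem:formal}, we may assume that all rings in question are connective. Write $Y=\THH(Q)$.

We first note that a composite of two levelwise null maps of sequences $W\to W'\to W''$, in a stable $\infty$-category with colimits, is null as a map of sequences. Indeed, if $L_c$ is left adjoint to evaluation at $c$, there is a cofiber sequence
\[ \bigoplus_cL_{c+1}W_c\to\bigoplus_cL_cW_c\to W. \]
The map $W\to W'$ is null on the middle term, so it factors through $\bigoplus_c\Sigma L_{c+1}W_c$. Any map from this sum to $W'$ becomes null in $W''$.

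Now put $P_c=J_{B_c}\otimes Z_c$ for $c\geq5$. By Lemma~\ref{lem:trace}, both of the maps
\[ P_c\otimes_YP_c\to P_c\to Y \]
are null maps of $Y$-modules with $\T$-action. Their composite is thus null as a map of sequences, and so is its colimit. That colimit agrees with $J_B\otimes_YJ_B\to Y$ after $p$-completion. Lemma~\ref{lem:forget} and \eqref{eq:partialTC} now show that $\epsilon^4\colon\partial_B^4\KK\to\KK$ is null.
\end{proof}

\section{The $K$-theory of the $K(n)$-local sphere}\label{sec:sphere}

From now on we write $E=E_n$ for the Morava $E$-theory of the Honda formal group over $\F_{p^n}$, and $\G=\G_n$ for the extended Morava stabilizer group. We also put $D=L_{K(n)}E_{n+1}$. This is an even periodic commutative ring with
\[ \pi_0D=\big(W(\F_{p^{n+1}})[[u_1,\dots,u_n]][u_n^{-1}]\big)^\wedge_{\mathfrak m},\qquad \mathfrak m=(p,u_1,\dots,u_{n-1}). \]
Thus $\pi_0D$ is a complete regular local ring with residue field $\kappa=\F_{p^{n+1}}((u_n))$, over which the formal group has height exactly $n$. The following extension of $D$ has been studied by Torii~\cite{Tor}; we include a proof of the one property we use.

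\begin{lemma}\label{lem:torii}
There is a sequence $D_1\to D_2\to\cdots$ of faithfully flat finite \'etale $D$-algebras, with colimit $D_\infty$, and a map of commutative $D$-algebras $D_\infty\to L_{K(n)}(D\otimes E)$ which is a $K(n)$-equivalence.
\end{lemma}

\begin{proof}
Since $E$ is Landweber exact, $\pi_*(D\otimes E)$ is even and flat over $\pi_*D$. Moreover, $\Spec\pi_0(D\otimes E)$ is the fiber product of $\Spec\pi_0D$ and $\Spec\pi_0E$ over the moduli stack of formal groups. By flatness, the homotopy of $C=L_{K(n)}(D\otimes E)$ is the $\mathfrak m$-adic completion of $\pi_*(D\otimes E)$, and the Koszul complex $C/\mathfrak m$ has homotopy $\pi_*(D\otimes E)/\mathfrak m$.

The ideal $(p,v_1,\dots,v_{n-1})$ is invariant. Hence $\pi_0C/\mathfrak m$ is the $\kappa\otimes\F_{p^n}$-algebra classifying isomorphisms between the formal group over $\kappa$ and the Honda formal group. Both have height exactly $n$. By Lazard's theorem \cite[\S5]{Goe}, this algebra is an increasing union of nonzero finite \'etale $\kappa$-algebras $\kappa_1\subseteq\kappa_2\subseteq\cdots$.

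As $\pi_0D$ is complete, the $\kappa_j$ lift uniquely to finite \'etale $\pi_0D$-algebras. As $\pi_0C$ is complete, their inclusions lift uniquely to maps into $\pi_0C$. By \cite[\S7.5]{HA}, this diagram is realized by \'etale $D$-algebras $D_j$ with compatible maps to $C$. The resulting map $D_\infty\to C$ is an equivalence on Koszul complexes for $\mathfrak m$, and so it is a $K(n)$-equivalence.
\end{proof}

\begin{prop}\label{prop:sphere}
The unit $L_{K(n)}S\to E$ is a descent map.
\end{prop}

\begin{proof}
Write $Q=L_{K(n)}S$. By Theorem~\ref{thm:MU} and Lemma~\ref{lem:formal}\eqref{it:base}, the map $Q\to Q\otimes E_{n+1}$ is a descent map. By Lemma~\ref{lem:formal}\eqref{it:local}, it remains to show that the left vertical arrow in the diagram
\[\xymatrix{
Q\otimes E_{n+1}\ar[r]\ar[d]&D\ar[d]\ar@{=}[r]&D\ar[d]\\
E\otimes E_{n+1}\ar[r]&L_{K(n)}(D\otimes E)&D_\infty\ar[l]
}\]
is a descent map. The right vertical arrow is one, by Lemma~\ref{lem:torii} and Proposition~\ref{prop:etale}. The horizontal arrows are $K(n)$-equivalences between $E_n$-local spectra, and hence local equivalences. Two applications of Lemma~\ref{lem:formal}\eqref{it:invariance} finish the proof.
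\end{proof}

We next spell out the meaning of continuous homotopy fixed points. The map $L_{K(n)}S\to E$ is a $K(n)$-local pro-Galois extension with group $\G$; see \cite{DH} and \cite[\S5.4]{Rog08}. Accordingly there is a contravariant functor $T\mapsto E(T)$ from profinite $\G$-sets to $K(n)$-local commutative rings. It takes limits to colimits and finite disjoint unions to products, and $E(\G/H)=E^{hH}$ for closed subgroups $H$.

Algebraic $K$-theory preserves finite products and filtered colimits. Also, the map from a filtered colimit of $K(n)$-local rings to its $K(n)$-localization is a local equivalence. By Theorem~\ref{thm:LMMT}(a) we get
\[ \KK(E)\simeq\colim_U\KK(E^{hU}),\qquad \KK\big(E(\G\times H^q)\big)\simeq\colim_U\prod_{(H/H\cap U)^q}\KK(E), \]
where $U$ runs through the open normal subgroups of $\G$. The first formula expresses the continuity of the $\G$-action. It shows that $\pi_t(V\otimes\KK(E))$ is a discrete $\G$-module whenever $V$ is a finite spectrum of type $n+1$. The second spectrum is the spectrum $\Mapc(H^q,\KK(E))$ of continuous cochains. After smashing it with $V$, its homotopy groups are the locally constant functions $H^q\to\pi_*(V\otimes\KK(E))$. The \v{C}ech nerve of $\G\to\G/H$ is $\G\times H^\bullet$, and we set
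\[ \KK(E)^{hH}=\Tot\KK\big(E(\G\times H^\bullet)\big)=\Tot\Mapc(H^\bullet,\KK(E)). \]
For an $E^{hH}$-algebra $R$, the spectrum $\KK(R\otimes_{E^{hH}}E)^{hH}$ is defined in the same way.

\begin{theorem}\label{thm:main}
Let $H\subseteq\G$ be a closed subgroup. Then $E^{hH}\to E$ is a descent map, and
\[ \KK(E^{hH})\simeq\KK(E)^{hH}. \]
More generally, $\KK(R)\simeq\KK(R\otimes_{E^{hH}}E)^{hH}$ for every $E^{hH}$-algebra $R$. For every finite spectrum $V$ of type $n+1$ there is a strongly convergent spectral sequence
\begin{equation}\label{eq:HFPSS}
H^s_c\big(H,\pi_t(V\otimes\KK(E))\big)\Rightarrow\pi_{t-s}\big(V\otimes\KK(E^{hH})\big)
\end{equation}
with a horizontal vanishing line at a finite page.
\end{theorem}

\begin{proof}
Base change Proposition~\ref{prop:sphere} to $E^{hH}$, and localize at $K(n)$. By parts \eqref{it:base} and \eqref{it:invariance} of Lemma~\ref{lem:formal}, the map $E(\G/H)\to E(\G/H\times\G)$ is a descent map.

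Choose a continuous section $\sigma$ of $\G\to\G/H$. The formula $(x,g)\mapsto g\,\sigma(g^{-1}x)$ defines a $\G$-map $\G/H\times\G\to\G$ over $\G/H$. It induces a map of commutative $E^{hH}$-algebras $E\to E(\G/H\times\G)$, so $E^{hH}\to E$ is a descent map by Lemma~\ref{lem:formal}\eqref{it:refine}.

The $(q+1)$-fold tensor power of $E$ over $E^{hH}$ maps to $E(\G\times H^q)$ by a local equivalence. The remaining claims therefore follow from Proposition~\ref{prop:tot} and Theorem~\ref{thm:LMMT}(a).
\end{proof}

\begin{rem}
The only step of the proof which does not apply to $\KT$ is the use of Theorem~\ref{thm:HR}. The only property of $E$ used in Proposition~\ref{prop:sphere} is Lemma~\ref{lem:torii}, which general profinite Galois extensions do not share. The two counterexamples of~\cite{BHLS} recalled in the introduction show that neither restriction can simply be dropped.
\end{rem}

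\section{Finite Galois extensions}\label{sec:finite}

In this section $G$ is a finite group and $A\to B$ is a $T(n)$-local $G$-Galois extension in the sense of~\cite{Rog08}. Every $K(n)$-local Galois extension is of this kind. We say that the extension \emph{satisfies descent} if $\KT(A)\to\KT(B)^{hG}$ is an equivalence. By \cite[\S4]{CMNN24}, this holds when $G$ is a $p$-group.

As in~\cite{HS}, it helps to trade fixed points for orbits. Kuhn's theorem~\cite{Kuhn} says that the norm map for a finite group is an equivalence in each telescopically local category. For a ring $R$ with $G$-action, let $R[G]$ be the twisted group ring, so that $\Perf(R[G])=\Perf(R)_{hG}$.

\begin{lemma}\label{lem:assembly}
There is an equivalence $\KT(B[G])\simeq\KT(A)$. The extension $A\to B$ satisfies descent if and only if the assembly map $\KT(B)_{hG}\to\KT(B[G])$ is an equivalence.
\end{lemma}

\begin{proof}
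Both $\Perf(A)$ and $\Perf(B[G])$ are thick subcategories of $\Perf(B)^{hG}$. Let $\mathcal D$ be any one of these three categories. Fix a finite spectrum $V$ of type $n$, and let $\mathcal D_0\subseteq\mathcal D$ be the thick subcategory generated by the objects $X\otimes V$ with $X\in\mathcal D$. The mapping spectra of $\mathcal D/\mathcal D_0$ are annihilated by $V$, so they are $T(n)\oplus T(n+1)$-acyclic. Hence $\KT(\mathcal D_0)\simeq\KT(\mathcal D)$.

By Kuhn's theorem and \cite[\S6.3]{Rog08}, the extension is faithful. So $T(n)$-local $B$-modules with semilinear $G$-action are equivalent to $T(n)$-local $A$-modules~\cite{Mat16}. Under this equivalence the objects of $\mathcal D$ are dualizable, and those of $\mathcal D_0$ are therefore compact. Furthermore $\mathcal D_0$ contains $A\otimes V$ or $B\otimes V$. Each of these is a compact generator, the second because $B$ is self-dual and faithful. In all three cases, then, $\mathcal D_0$ is the category of compact $T(n)$-local $A$-modules. It follows that both inclusions into $\Perf(B)^{hG}$ are equivalences on $\KT$.

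Finally, the composite
\[ \KT(B)_{hG}\to\KT(B[G])\xrightarrow{\ \simeq\ }\KT\big(\Perf(B)^{hG}\big)\to\KT(B)^{hG} \]
is the norm map \cite[\S2]{CMNN24}, which is an equivalence.
\end{proof}

Let $R$ be a ring with $G$-action. For $g\in G$, write $\THH(R;g)$ for $\THH$ with coefficients in the bimodule $R$ twisted on one side by $g$. Sorting the cyclic bar construction by the product of the group elements gives the usual decomposition of underlying spectra
\begin{equation}\label{eq:sectors}
\THH(R[H])\simeq\Big(\bigoplus_{g\in G}(G/H)^g_+\otimes\THH(R;g)\Big)_{hG},
\end{equation}
naturally in $R$ and in the orbit $G/H$. Equivalently, $\THH$ of a colimit of categories over a space is a colimit over its free loop space; see~\cite{CCRY}. When $g$ has order prime to $p$, its summand only sees the fixed locus of $g$.

\begin{lemma}\label{lem:sector}
Let a group $G$ of prime order $\ell\neq p$ act on a commutative ring $R$, and let $C$ be the colimit of this action in commutative rings. For $g\neq1$, the map $\THH(R;g)\to\THH(C;g)=\THH(C)$ is a $p$-adic equivalence.
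\end{lemma}

\begin{proof}
All colimits in this proof are formed in commutative rings, where they preserve $p$-adic equivalences. For a space $X$, let $R^{\otimes X}$ be the colimit of the constant $X$-indexed diagram. If $X\to X'$ is a mod $p$ homology equivalence, then $R^{\otimes X}\to R^{\otimes X'}$ is a $p$-adic equivalence. Indeed, if $R$ is free on a spectrum $N$, then this map is obtained by applying the free functor to $N\otimes X_+\to N\otimes X'_+$, and a general $R$ is a colimit of free commutative rings.

Now $\THH(R;g)$ is the coequalizer of $1$ and $g$. In other words, it is the colimit of the diagram $R$ restricted along $g\colon S^1\to BG$. The map in the statement is the map of colimits induced by
\[ (g,\mathrm{id})\colon S^1\to BG\times S^1. \]
On fibers over $BG$ this is the connected $\ell$-fold covering of the circle, which is a mod $p$ homology equivalence. The claim follows by taking the colimit first along the fibers and then over $BG$.
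\end{proof}

\begin{theorem}\label{thm:finite}
For every finite group $G$ and every $T(n)$-local $G$-Galois extension $A\to B$, there are equivalences
\[ \KT(B)_{hG}\xrightarrow{\ \simeq\ }\KT(A)\xrightarrow{\ \simeq\ }\KT(B)^{hG}. \]
\end{theorem}

\begin{proof}
Put $R=\tau_{\geq0}B$. By Theorem~\ref{thm:LMMT}, we have $\KT(B[H])\simeq L_{T(n+1)}\TC(R[H])$ for every subgroup $H$. By Lemma~\ref{lem:assembly}, we may prove either descent or that assembly is an equivalence.
\begin{enumerate}[(a)]
\item Suppose that $G$ has prime order $\ell\neq p$. Let $C$ be as in Lemma~\ref{lem:sector}; it is connective, and we give it the trivial action. Consider the square of cyclotomic spectra
\[\xymatrix{
\THH(R)_{hG}\ar[r]\ar[d]&\THH(R[G])\ar[d]\\
\THH(C)_{hG}\ar[r]&\THH(C[G]).
}\]
By \eqref{eq:sectors}, the horizontal cofibers consist of the summands with $g\neq1$. By Lemma~\ref{lem:sector}, the square is a pushout after $p$-completion. In view of Theorems~\ref{thm:LMMT}(b) and~\ref{thm:CMM}, the assembly maps for $R$ and for $C$ have the same cofiber on $\KT$. By Theorem~\ref{thm:LMMT}(a), it now suffices to show that $C$, and hence $C[G]$, is $T(n)\oplus T(n+1)$-acyclic.

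The ring $C$ is $T(n+1)$-acyclic because it is an $R$-algebra. Its localization $L_{T(n)}C$ is the colimit of the action on $B$ in $T(n)$-local commutative rings. Since $BG$ is connected, it is also the colimit in $T(n)$-local commutative $A$-algebras. So the structure map $\iota\colon B\to L_{T(n)}C$ satisfies $\iota g\simeq\iota$ as a map of $A$-algebras. The two maps $(\iota,\iota)$ and $(\iota,\iota g)$ out of
\[ L_{T(n)}(B\otimes_AB)\simeq\prod_GB \]
are therefore homotopic. For $g\neq1$, they send the idempotent of the identity factor to $1$ and to $0$ respectively. Thus $L_{T(n)}C=0$.

\item Suppose that $G$ is cyclic. By the Galois correspondence \cite[\S7.2]{Rog08}, the extension is a tower of Galois extensions of prime degree. Each of these satisfies descent, by (a) or by~\cite{CMNN24}. Taking homotopy fixed points in stages, so does $A\to B$.

\item In general, let $\mathcal O$ be the category of orbits $G/H$ with $H$ cyclic. For every $g\in G$, the space $\colim_{\mathcal O}(G/H)^g$ is contractible, being the colimit of the functor corepresented by $G/\langle g\rangle$. By \eqref{eq:sectors}, the map $\colim_{\mathcal O}\THH(R[H])\to\THH(R[G])$ is an equivalence. Theorem~\ref{thm:CMM}, together with (b) for the extensions $B^{hH}\to B$, now gives
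\[ \KT(B[G])\simeq\colim_{\mathcal O}\KT(B[H])\simeq\colim_{\mathcal O}\KT(B)_{hH}\simeq\KT(B)_{hG}. \]
By naturality of assembly in the orbit, the composite from right to left is the assembly map.\qedhere
\end{enumerate}
\end{proof}

\section{Applications to Gross--Hopkins duality}\label{sec:duality}

A duality functor turns colimits into limits, so a description of a spectrum as a limit says little about its dual. In~\cite{HS} this difficulty is met by showing that $KO$ is also the homotopy orbit spectrum of $KU$. Theorem~\ref{thm:finite} and the vanishing line in Theorem~\ref{thm:main} play the same role for algebraic $K$-theory.

For a $K(n+1)$-local spectrum $X$, let $IX=F(M_{n+1}X,I_{\Q/\Z})$ be its Gross--Hopkins dual, where $M_{n+1}$ is the monochromatic layer.

\begin{cor}\leavevmode
\begin{enumerate}[(a)]
\item For every finite $K(n)$-local $G$-Galois extension $A\to B$, we have
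\[ I\KK(A)\simeq\big(I\KK(B)\big)^{hG}. \]
\item For every closed subgroup $H\subseteq\G$ and every finite spectrum $V$ of type $n+1$, there is a strongly convergent spectral sequence
\[ H_s^c\big(H,\pi_t(V\otimes I\KK(E))\big)\Rightarrow\pi_{s+t}\big(V\otimes I\KK(E^{hH})\big) \]
whose $E^2$-term is the continuous homology of a profinite module.
\end{enumerate}
\end{cor}

\begin{proof}
Localizing Theorem~\ref{thm:finite} gives $\KK(A)\simeq\KK(B)_{hG}$. The functor $M_{n+1}$ takes $K(n+1)$-local colimits to colimits of spectra \cite[\S6]{HoSt}, so $I$ takes them to limits. This proves (a).

For (b), let $V^\vee$ be the Spanier--Whitehead dual of $V$. For $K(n+1)$-local $X$ we have $V^\vee\otimes M_{n+1}X\simeq V^\vee\otimes X$, so $\pi_t(V\otimes IX)$ is the Pontryagin dual of $\pi_{-t}(V^\vee\otimes X)$. Apply Pontryagin duality to the spectral sequence \eqref{eq:HFPSS} for $V^\vee$. It converts continuous cohomology of a discrete torsion module into continuous homology of the dual module. Convergence is preserved because of the horizontal vanishing line.
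\end{proof}

Taking $H=\G$ gives a spectral sequence for the Gross--Hopkins dual of $\KK(L_{K(n)}S)$ whose input is the dual of $\KK(E_n)$ with its $\G_n$-action. We do not compute that input here.

\end{document}
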